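# Exact strong-coupling asymptotics for the spectral function and the phonon distribution of the Fröhlich polaron

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Fröhlich polaron at total momentum zero, without ultraviolet cutoff, as the coupling constant $\alpha$ tends to infinity. We determine the leading behaviour of the spectral measure of the bare electron on all energy scales. Its peak has width $\alpha^{2/3}$ and a non-Gaussian limiting shape, and its upper tail is an explicit power law. Its lower tail is governed, down to the Pekar energy, by a time-dependent variational problem. We also prove a large deviation principle for the number of phonons in the ground state. The rate function is strictly smaller than the Poisson rate predicted by the Pekar ansatz, except at the mean.

## 1. Introduction

We consider the Fröhlich Hamiltonian at total momentum zero,
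$$
H=\frac12P_f^2+N+\frac{\sqrt\alpha}{\sqrt2\,\pi}\int_{\mathbb R^3}\frac{a_k+a_k^*}{|k|}\,dk,
$$
on the bosonic Fock space over $L^2(\mathbb R^3)$. Here $N$ is the number operator, $P_f$ is the field momentum, and $\alpha>0$. (The coupling constant of the physics literature is $\sqrt2\,\alpha$.) Let $\Omega$ be the vacuum, $E_0=\inf\operatorname{spec}H$, and $\Psi$ the normalized ground state.

The *spectral function* is the spectral measure $\mu_\alpha$ of $H$ in the state $\Omega$. It is the energy distribution of a bare electron, and is determined by the Green function
$$
G(T):=\langle\Omega,e^{-TH}\Omega\rangle=\int e^{-T\omega}\mu_\alpha(d\omega).
$$
The *phonon weights* are $Z_n=\|\Pi_n\Psi\|^2$, where $\Pi_n$ projects onto $N=n$. Our goal is to find the asymptotics of $\mu_\alpha$ and of $(Z_n)_{n\ge0}$ as $\alpha\to\infty$.

We first review earlier work. Donsker and Varadhan [9] and Lieb and Thomas [14] proved that $E_0\sim-g\alpha^2$, where $g\approx0.217$ is Pekar's constant. The next term was obtained in [6]. The effective mass is treated in [3, 5], and excited eigenvalues near $E_0$ in [17]. These results locate parts of the spectrum, but do not say how the weight of $\Omega$ is distributed over it.

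Mishchenko, Prokof'ev, Sakamoto and Svistunov [16] computed $\mu_\alpha$ and $(Z_n)$ by diagrammatic Monte Carlo. On the rigorous side, a path-integral formula for the boson number distribution of the Nelson model appears in [4], and a renewal formula for $Z_0$ in [18]. The preprint [20] studies $Z_0$ at strong coupling for polaron models with regular interactions. For the Fröhlich model, the strong-coupling behaviour of the two full distributions has, to our knowledge, remained open.

There is a natural guess. If the electron is frozen in the Pekar state, the field becomes a displaced oscillator. The phonon number is then Poisson with mean $2g\alpha^2$, and the spectral function has a Gaussian peak with width of order $\alpha$. Our main results show that neither prediction is correct.

**Theorem 1.1.** *Let $\alpha\to\infty$, and let $E=E(\alpha)$ satisfy $\alpha^{-2/3}E\to\infty$.*

*(a) If $E\le g\alpha^2$, then*
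$$
\log\mu_\alpha\big((-\infty,-E]\big)\sim-\alpha^2J(E/\alpha^2).
$$
*The function $J:[0,g]\to[0,\infty)$ is continuous, convex and strictly increasing, and $J(x)\sim\frac4{3\sqrt{3g}}x^{3/2}$ as $x\to0$.*

*(b) The law of $\alpha^{-2/3}\omega$ under $\mu_\alpha$ converges weakly to the probability measure $\mu_*$ determined by*
$$
\int e^{-s\omega}\mu_*(d\omega)=\mathbb E\,e^{s^{3/2}Y}\quad(s\ge0),\qquad Y=\frac12\int_0^1\!\!\int_0^1\frac{dt\,dt'}{|B_t-B_{t'}|},
$$
*where $B$ is a standard Brownian motion in $\mathbb R^3$.*

*(c) We have $\mu_\alpha([E,\infty))\sim\frac{2\sqrt2}{3\pi}\,\alpha E^{-3/2}$.*

**Theorem 1.2.** *If $\alpha\to\infty$ and $n/\alpha^2\to\nu\in[0,\infty)$, then*
$$
\alpha^{-2}\log Z_n\to-I(\nu).
$$
*The law of $N/\alpha^2$ in the ground state satisfies a large deviation principle with speed $\alpha^2$ and continuous rate function $I$. Moreover, $I(2g)=0$,*
$$
0<I(\nu)<\nu\log\frac\nu{2g}-\nu+2g\qquad\text{for all }\nu\ne2g,\tag{1.1}
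$$
*and*
$$
\tfrac74g\le I(0)\le\tfrac{11}6g,\qquad I(\nu)=\tfrac12\nu\log\nu+O(\nu)\quad(\nu\to\infty).\tag{1.2}
$$

The rate functions are given by
$$
J(x)=\sup_{T>0}\{xT-\Lambda(T)\},\qquad\Lambda(T)=\sup_\psi\Big\{\tfrac12Q_T(\psi)-K(\psi)\Big\},\tag{1.3}
$$
$$
I(\nu)=\nu\log\nu-\nu+\inf_\psi\big\{2A_\infty(\psi)-\nu\log\|z_\infty(\psi)\|^2\big\}.\tag{1.4}
$$
The supremum defining $\Lambda(T)$ is over profiles on $[0,T]$, and the infimum is over admissible profiles. We use the following notation, where $\|\cdot\|$ is the norm of $L^2(\mathbb R^3)$ or of Fock space, and $0\log0=0$.

*(i)* For a finite measure $\rho$ on $\mathbb R^3$, its *field* is $\sigma(\rho)=\pi^{-3/2}|\cdot|^{-2}*\rho$. Thus
$$
\langle\sigma(\rho),\sigma(\rho')\rangle=\iint\frac{\rho(dx)\rho'(dx')}{|x-x'|}.
$$

*(ii)* Let $\mathcal S=\{\psi\in H^1(\mathbb R^3):\psi\ge0,\ \|\psi\|=1\}$. The *Pekar functional* is $P(\psi)=\|\sigma(\psi^2)\|^2-\frac12\|\nabla\psi\|^2$, and $g=\sup_{\mathcal S}P$.

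*(iii)* For a family $(\rho_t)$ of probability measures and a kernel $k\ge0$ on $[0,T]^2$, set
$$
Q[k]=\int_0^T\!\!\int_0^Tk(s,t)\iint\frac{\rho_s(dx)\rho_t(dx')}{|x-x'|}\,ds\,dt,\qquad Q_T=Q[e^{-|s-t|}],
$$
$$
z_T=\int_0^Te^{-t}\sigma(\rho_t)\,dt,\qquad y_T=\int_0^Te^{t-T}\sigma(\rho_t)\,dt.
$$

*(iv)* A *profile* is a step function $t\mapsto\psi_t\in\mathcal S$ with finitely many steps. We evaluate (iii) at $\rho_t=\psi_t^2$, write $\sigma_t=\sigma(\psi_t^2)$, and set
$$
K(\psi)=\frac12\int_0^T\|\nabla\psi_t\|^2dt,\qquad A_T(\psi)=\int_0^T\big(g-P(\psi_t)+\|\sigma_t-y_t\|^2\big)dt.
$$
A profile on $[0,\infty)$ is *admissible* if its last value maximizes $P$.

Theorems 1.1(a) and 1.2 are logarithmic asymptotics. They do not give prefactors, and Theorem 1.1 does not resolve individual eigenvalues.

For Theorem 1.1, we first show that $\alpha^{-2}\log G(T)\to\Lambda(T)$. This uses the periodization method of [9]; related time-dependent variational formulas appear in [7]. To invert the Laplace transform, we need $\Lambda$ to be differentiable, although the functional in (1.3) is not concave. We prove this by comparing maximizers for different kernels through a dilation argument.

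For Theorem 1.2, the difficulty is that the limit $T\to\infty$ must be taken before $\alpha\to\infty$. The upper bound follows from an operator norm estimate. For the lower bound, we pair a Fock vector having nonnegative kernels with tensor powers of one nonnegative function. This device is used for Wiener chaos expansions in [1, 2]. We then attach an almost optimal profile to a long polaron path, at a time when the field of that path is close to a Pekar field.

Section 2 collects known results. Section 3 gives the asymptotics on a bounded time interval, and Section 4 the differentiability of $\Lambda$. Section 5 treats the spectral function. Sections 6 and 7 contain the upper and lower bounds for $Z_n$. Appendix A proves (1.1) and (1.2).

## 2. Background

In this section, we state the results that we take from the literature, together with some elementary identities.

We write $\lambda=\alpha^2$ and $X_t=\alpha B_t$, so that $X$ is a Brownian motion run at speed $\lambda$. Inside an expectation, the functionals in (iii) are evaluated at $\rho_t=\delta_{X_t}$. Comparing kernels gives $\|z_T\|^2,\|y_T\|^2\le Q_T$.

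**The Pekar problem.** Up to translations, $P$ has a unique maximizer $\psi_P$, which is radial [13]. Every maximizing sequence converges to $\psi_P$ in $H^1$ after translations [15]. We write $\phi_w=\sigma(\psi_P^2(\cdot-w))$. By dilation,
$$
\sup_{\mathcal S}\Big\{c\|\sigma(\psi^2)\|^2-\tfrac12\|\nabla\psi\|^2\Big\}=c^2g\quad(c>0),\qquad\|\phi_w\|^2=\|\nabla\psi_P\|^2=2g.\tag{2.1}
$$
Taking $c=2$ gives
$$
\|\sigma(\psi^2)\|^2\le3g+(g-P(\psi)).\tag{2.2}
$$
By [9, 14],
$$
E_0\le-g\lambda,\qquad E_0/\lambda\to-g.\tag{2.3}
$$

**The action.** For a profile, $\dot y_t=\sigma_t-y_t$ and $Q_T=2\int_0^T\langle y_t,\sigma_t\rangle dt$. Hence
$$
Q_T+\|y_T\|^2-2K=2gT-2A_T.\tag{2.4}
$$
If $\psi_t=\psi_P(\cdot-w)$ for $t\ge S$, then $\sigma_t-y_t=e^{S-t}(\phi_w-y_S)$ for those $t$, so
$$
2A_\infty=2A_S+\|y_S-\phi_w\|^2.\tag{2.5}
$$

**The Feynman–Kac formula.** Let $\operatorname{Exp}(f)=\bigoplus_nf^{\otimes n}/\sqrt{n!}$. We pass to position space, dilate by $\alpha$, and change the sign of the field. This unitary transformation fixes $\Omega$ and commutes with $N$. The Feynman–Kac formula ([11] and [10, Section 3]) then reads
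$$
\Phi_T:=e^{-TH}\Omega=\mathbb E\big[e^{\lambda Q_T/2}\operatorname{Exp}(\alpha z_T)\big],\qquad G(T)=\mathbb E\,e^{\lambda Q_T/2}.\tag{2.6}
$$
The ground state exists, is unique, and is not orthogonal to $\Omega$; see [18, Section 1] and the references there. With a suitable phase for $\Psi$, the spectral theorem gives
$$
\Phi_S/\|\Phi_S\|\to\Psi\qquad(S\to\infty).\tag{2.7}
$$
Let $\theta_x$ denote translation by $x$, and use primes for the independent path $X_{T+\cdot}-X_T$. Then
$$
Q_{T+S}=Q_T+Q_S'+2\langle y_T,\theta_{X_T}z_S'\rangle,\qquad z_{T+S}=z_T+e^{-T}\theta_{X_T}z_S'.\tag{2.8}
$$

**The tube property.** Let $\rho^B_t=t^{-1}\int_0^t\delta_{B_s}ds$. For every $\varepsilon>0$,
$$
\limsup_{t\to\infty}\frac1t\log\mathbb E\Big[e^{t\|\sigma(\rho^B_t)\|^2};\ \inf_w\|\sigma(\rho^B_t)-\phi_w\|>\varepsilon\Big]<g.\tag{2.9}
$$
Without the restriction, the limit is $g$ [9]. Estimate (2.9) follows from König and Mukherjee [12, Theorem 1.1], which states it for the uniform distance between Coulomb potentials. Indeed, for probability measures,
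$$
\|\sigma(\rho)-\sigma(\rho')\|^2\le2\big\||\cdot|^{-1}*(\rho-\rho')\big\|_\infty.
$$

## 3. Asymptotics on a bounded time interval

In this section, we fix $T$ and prove the following result.

**Proposition 3.1.** *Let $k_1,k_2\ge0$ be continuous on $[0,T]^2$. Let $F:[0,\infty)^2\to\mathbb R$ be Lipschitz and nondecreasing in each variable. Then*
$$
\lim_{\lambda\to\infty}\frac1\lambda\log\mathbb E\,e^{\lambda F(Q[k_1],Q[k_2])}=\sup_\psi\big\{F(Q[k_1],Q[k_2])-K\big\}<\infty.
$$

We begin with a form of the Donsker–Varadhan lower bound. Let $\mathcal L=\delta_{X_t}(dx)\,dt$ be the space-time occupation measure on $[0,T]\times\mathbb R^3$.

**Lemma 3.2.** *Let $\psi$ be a profile, $U$ a weakly open set containing $\psi_t^2(x)\,dx\,dt$, and $O\subset\mathbb R^3$ a nonempty open set. Then*
$$
\liminf_{\lambda\to\infty}\lambda^{-1}\log\mathbb P(\mathcal L\in U,\ X_T\in O)\ge-K(\psi).
$$

*Proof.* Let $\psi^i$ be the value of the profile on $[t_{i-1},t_i)$. By approximation in $H^1$, we may assume that each $\psi^i$ is smooth, strictly positive, and proportional to $e^{-|x|}$ outside a ball. Let $\mathbb Q$ be the law of the diffusion started at $0$ with generator $\lambda(\frac12\Delta+\nabla\log\psi_t\cdot\nabla)$. Girsanov's formula gives
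$$
\frac{d\mathbb P}{d\mathbb Q}=\prod_i\frac{\psi^i(X_{t_{i-1}})}{\psi^i(X_{t_i})}\exp\Big(\lambda\int_0^T\frac{\Delta\psi_t}{2\psi_t}(X_t)\,dt\Big).
$$
On the $i$-th interval, the diffusion is ergodic with invariant density $(\psi^i)^2$. Under $\mathbb Q$, therefore, $\mathcal L$ converges in probability to $\psi_t^2dx\,dt$, and $X_{t_i}$ converges in law to $(\psi^i)^2dx$. In particular, the $\mathbb Q$-probability of our event has a positive lower limit.

The functions $\Delta\psi^i/\psi^i$ are bounded and continuous, so $\lambda^{-1}\log(d\mathbb P/d\mathbb Q)\to-K(\psi)$ in $\mathbb Q$-probability. This proves Lemma 3.2. ∎

*Proof of Proposition 3.1.* By (2.1), $Q[k_j]\le C\sqrt K$ for every profile, so the supremum is finite. The functionals $Q[k_j]$ are weakly lower semicontinuous in $\mathcal L$. Since $F$ is nondecreasing, Lemma 3.2 gives the lower bound. We prove the upper bound in three steps.

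**Step 1: truncation.** For small $\eta>0$, put
$$
V_\eta(x)=\big(\min\{|x|^{-1},\eta^{-1}\}-\eta\big)_+,\qquad U_\eta(x)=|x|^{-1}1_{\{|x|\le\eta\}}.
$$
Then $V_\eta\le|x|^{-1}\le V_\eta+\eta+U_\eta$, and $\sup_x\mathbb E\int_0^\infty U_\eta(x+B_s)ds=2\eta$. Jensen's inequality in the earlier time variable, followed by Khasminskii's lemma, gives
$$
\mathbb E\exp\Big(c\lambda\int_0^T\!\!\int_0^TU_\eta(X_t-X_s)\,ds\,dt\Big)\le\mathbb E\exp\Big(2cT\int_0^\infty U_\eta(B_s)\,ds\Big)\le2
$$
whenever $8cT\eta\le1$.

Let $F^\eta$ be our functional with $|x|^{-1}$ replaced by $V_\eta$. It suffices to show that, for $p>1$,
$$
\limsup_{\lambda\to\infty}\lambda^{-1}\log\mathbb E\,e^{p\lambda F^\eta}\le\sup_\psi\{pF^\eta-K\}.\tag{3.1}
$$
Indeed, for small $\eta$, Hölder's inequality then bounds the required upper limit by $C\eta+\sup\{F-K/p\}$. We let $\eta\to0$ and then $p\to1$. The supremum is a finite convex function of $1/p$, and hence is continuous.

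**Step 2: periodization.** Divide $[0,T]$ into $m$ equal intervals. Replace $k_1,k_2$ by their maxima on the resulting squares, and replace $V_\eta$ by its periodization on the torus of side $\ell>2/\eta$. Both operations increase $F^\eta$. Call the resulting functional $F^{\rm per}$.

This is a continuous function of the $m$ occupation measures on the torus. The large deviation upper bound of [8] is uniform in the starting point, so the Markov property extends it to these $m$ measures jointly. By Varadhan's lemma, the left side of (3.1) is at most $\sup_\varphi\{pF^{\rm per}-K\}$. Here $\varphi=(\varphi_1,\dots,\varphi_m)$ ranges over normalized nonnegative $H^1$ functions on the torus.

**Step 3: return to $\mathbb R^3$.** Choose a smooth compactly supported $\chi\ge0$, equal to $1$ on a cube of side $\ell-2\sqrt\ell$, such that
$$
\sum_{j\in\mathbb Z^3}\chi^2(\cdot+\ell j)=1,\qquad\sum_{j\in\mathbb Z^3}|\nabla\chi|^2(\cdot+\ell j)\le C/\ell.
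$$
For any $a\in\mathbb R^3$, the function $\psi_i=\chi(\cdot-a)\varphi_i$ belongs to $\mathcal S$, and $\|\nabla\psi_i\|^2\le\|\nabla\varphi_i\|^2+C/\ell$.

Let $D$ be the complement in the torus of the concentric cube of side $\ell-2\sqrt\ell-2/\eta$. The periodized interaction of $\varphi_i^2$ and $\varphi_j^2$ exceeds the $V_\eta$-interaction of $\psi_i^2$ and $\psi_j^2$ by at most $\eta^{-1}\int_{D+a}\varphi_i^2$. Averaging over $a$, we find one value for which
$$
\sum_i\int_{D+a}\varphi_i^2\le C_\eta m\ell^{-1/2}.
$$
These errors are uniform in $\varphi$ and vanish as $\ell\to\infty$. Since $V_\eta$ is bounded, the error from changing $k_1,k_2$ vanishes as $m\to\infty$. This proves (3.1) and Proposition 3.1. ∎

In particular, by (2.6),
$$
\lambda^{-1}\log G(T)\to\Lambda(T).\tag{3.2}
$$
It follows that $\Lambda$ is convex.

## 4. Differentiability of the variational constant

In this section, we show that $\Lambda$ is continuously differentiable.

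For a symmetric $m\times m$ matrix $\kappa$ with positive entries, consider the functional
$$
\frac12\sum_{i,j}\kappa_{ij}D_{ij}-\frac12\sum_i\|\nabla\psi_i\|^2,\qquad D_{ij}=\langle\sigma(\psi_i^2),\sigma(\psi_j^2)\rangle,\tag{4.1}
$$
on $\mathcal S^m$.

**Lemma 4.1.** *The functional (4.1) has a maximizer whose components are radially decreasing. Suppose that $\kappa\le b\tilde\kappa$ entrywise, and that $\psi,\tilde\psi$ are such maximizers for $\kappa,\tilde\kappa$. Then $D_{ij}\le b\tilde D_{ij}$ for all $i,j$.*

*Proof.* **Step 1: existence.** Relax the constraints to $\|\psi_i\|\le1$. The supremum is finite, and it is positive by dilation. By the Riesz and Pólya–Szegő inequalities, there is a radially decreasing maximizing sequence. It is bounded in $H^1$, and hence precompact in $L^{12/5}$. The Hardy–Littlewood–Sobolev inequality gives a nonzero maximizer of the relaxed problem.

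Put $V_i=\sum_j\kappa_{ij}|\cdot|^{-1}*\psi_j^2$. The interaction is convex in $\psi_i^2$, so $\psi_i$ also maximizes its linearization
$$
\int V_if^2-\frac12\|\nabla f\|^2\quad\text{over }\|f\|\le1.
$$
The potential $V_i$ is bounded and has a nonzero Coulomb tail, so $-\frac12\Delta-V_i$ has a negative lowest eigenvalue. Therefore $\psi_i$ is its normalized positive ground state. In particular, $\psi_i\in\mathcal S\cap H^2$, and $\psi_i$ is bounded.

**Step 2: Sturm comparison.** Let $M_i(r)=\int_{|x|\le r}\psi_i^2$, and define $\tilde M_i$ similarly. We claim that, for $a>0$,
$$
bM_j(r)\le a\tilde M_j(ar)\ \ \text{for all }j,r\quad\Longrightarrow\quad M_i(r)\le\tilde M_i(ar)\ \ \text{for all }i,r.\tag{4.2}
$$
The function $\hat\psi=a^{3/2}\tilde\psi_i(a\,\cdot)$ is the ground state for the potential $\hat V=a^2\tilde V_i(a\,\cdot)$. By Newton's theorem,
$$
-r^2V_i'(r)=\sum_j\kappa_{ij}M_j(r),\qquad-r^2\hat V'(r)=a\sum_j\tilde\kappa_{ij}\tilde M_j(ar).
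$$
The hypothesis in (4.2) thus makes $\hat V-V_i$ nonincreasing.

Let $u=r\psi_i$, $\hat u=r\hat\psi$, and $W=\hat u'u-\hat uu'$. Then $W(0)=W(\infty)=0$, and
$$
W'=-2(\hat V-V_i+c)\hat uu
$$
for a constant $c$. Hence $W$ first decreases and then increases, so $W\le0$. This means that $\hat\psi/\psi_i$ is nonincreasing. Since both functions are normalized, (4.2) follows.

**Step 3: iteration.** Each $M_j$ and $\tilde M_j$ is comparable to $\min\{r^3,1\}$. The hypothesis in (4.2) therefore holds for all large $a$.

Suppose that the conclusion holds for some $a>b$, and put $a'=(ba^3)^{1/4}\in(b,a)$. Since $\tilde\psi_j$ is radially decreasing, $\tilde M_j(r)/r^3$ is nonincreasing. Thus
$$
bM_j(r)\le b\tilde M_j(ar)\le b(a/a')^3\tilde M_j(a'r)=a'\tilde M_j(a'r).
$$
By (4.2), the conclusion holds for $a'$. The iterates of $a\mapsto a'$ converge to $b$, so $M_i(r)\le\tilde M_i(br)$. Finally, Newton's theorem gives
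$$
D_{ij}=\int_0^\infty M_i(r)M_j(r)\frac{dr}{r^2},\tag{4.3}
$$
and hence $D_{ij}\le b\tilde D_{ij}$. This proves Lemma 4.1. ∎

**Proposition 4.2.** *The function $\Lambda$ is $C^1$ on $(0,\infty)$, and*
$$
\tfrac g4T^3e^{-2T}\le\Lambda(T)\le\tfrac g4T^3,\qquad gT-2g\le\Lambda(T)\le gT.\tag{4.4}
$$
*In particular, $\Lambda'$ takes every value in $(0,g)$.*

*Proof.* Rescaling time and space gives $\Lambda(T)=T^3v(T)$, where
$$
v(T)=\sup_\psi\big\{\tfrac12Q[e^{-T|s-t|}]-K\big\}
$$
and the profiles are on $[0,1]$. For a constant kernel $c$, this supremum equals $c^2g/4$, by Cauchy–Schwarz and (2.1). This gives the first pair of bounds in (4.4). The second pair follows from the constant profile $\psi_P$ and from (2.4).

Let $v_m$ be the supremum over profiles that are constant on $m$ equal intervals $\Delta_i$. Then $v_m\to v$ pointwise. Moreover, $mv_m(T)$ is the maximum of (4.1) for
$$
\kappa_{ij}=m\iint_{\Delta_i\times\Delta_j}e^{-T|s-t|}ds\,dt.
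$$
For $0<h<\min\{T,1\}$, let $\kappa^\pm$ correspond to $T\pm h$, and let $D^\pm$ come from the maximizers of Lemma 4.1. Since $\kappa^+\le\kappa^-\le e^{2h}\kappa^+$, that lemma gives $D^+\le D^-\le e^{2h}D^+$.

Using both maximizers as trial functions at $T$, we obtain
$$
\begin{aligned}
v_m(T+h)+v_m(T-h)-2v_m(T)
&\le\frac1{2m}\sum_{i,j}\Big[(\kappa^++\kappa^--2\kappa)_{ij}D^+_{ij}+(\kappa^--\kappa)_{ij}(D^--D^+)_{ij}\Big]\\
&\le\frac{Ch^2}{2m}\sum_{i,j}\kappa^+_{ij}D^+_{ij}=2Ch^2v_m(T+h).
\end{aligned}
$$
The last equality is stationarity under dilations, and $C$ is an absolute constant. As $v_m\le g/4$, the second differences of $v$ are at most $C'h^2$. The function $v$ is also convex, being a supremum of convex functions of $T$. It is therefore $C^1$. This proves Proposition 4.2. ∎

## 5. The spectral function

In this section, we prove Theorem 1.1. Only the endpoint $E/\lambda\to g$ uses later sections, and those sections do not depend on this one.

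Put $\mathcal M(x)=\mathbb Ee^{xY}$. Brownian scaling and Proposition 3.1 give
$$
\mathcal M(e^{-T}\alpha T^{3/2})\le G(T)\le\mathcal M(\alpha T^{3/2}),\qquad\log\mathcal M(x)\sim\tfrac g4x^2\quad(x\to\infty).\tag{5.1}
$$

*Proof of (a).* By (4.4), $J$ is finite on $[0,g]$, vanishes at $0$, and is positive elsewhere. Being convex and lower semicontinuous, it is continuous and strictly increasing. As $x\to0$, the maximizing $T$ in (1.3) tends to $0$. Hence (4.4) gives
$$
J(x)\sim\sup_{T>0}\{xT-gT^3/4\}=\frac4{3\sqrt{3g}}x^{3/2}.
$$

We use the following standard form of the Gärtner–Ellis argument. Let $\xi_\beta$ be random variables such that $\beta^{-1}\log\mathbb Ee^{\beta s\xi_\beta}\to f(s)$ for all $s>0$, as $\beta\to\infty$. If $f$ is differentiable at $s$ and $f'(s)=x$, then
$$
\liminf_{\beta\to\infty}\beta^{-1}\log\mathbb P(|\xi_\beta-x|<\delta)\ge f(s)-sx\qquad(\delta>0).\tag{5.2}
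$$
Indeed, Chebyshev's inequality shows that the law tilted by $e^{\beta s\xi_\beta}$ concentrates at $x$.

Passing to a subsequence, assume that $E/\lambda\to x\in[0,g]$. In every case, the upper bound comes from $\mu_\alpha((-\infty,-E])\le e^{-TE}G(T)$.

**Case 1: $0<x<g$.** The upper bound follows from (3.2). For the lower bound, apply (5.2) to $-\omega/\lambda$ at a point $x'\in(x,g)$, which Proposition 4.2 allows. Then let $x'\downarrow x$.

**Case 2: $x=0$.** Take $\beta=E^{3/2}/\alpha\to\infty$ and $\xi_\beta=-\omega/E$. The relevant time $T=s\sqrt E/\alpha$ tends to $0$, so (5.1) gives $f(s)=gs^3/4$. Arguing as in Case 1, at the point $1$, we get
$$
\log\mu_\alpha((-\infty,-E])\sim-\frac4{3\sqrt{3g}}\,\beta\sim-\lambda J(E/\lambda).
$$

**Case 3: $x=g$.** The upper bound again follows from (3.2). By (2.3), $\mu_\alpha((-\infty,-E])\ge Z_0$. In view of Theorem 7.1, it suffices to prove $I(0)\le J(g)$.

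Split a profile on $[0,2T]$ at $T$, and read its second half backwards. The cross term in $Q_{2T}$ is $2\langle y_T,y_T'\rangle\le\|y_T\|^2+\|y_T'\|^2$, where $y_T'$ belongs to the reversed half. By (2.4),
$$
J(g)\ge2gT-\Lambda(2T)\ge2\inf_\psi A_T(\psi).
$$
By Lemma 6.2 with $\nu=0$, the lower limit of the right side is at least $I(0)$. ∎

*Proof of (b).* By (5.1), $G(s\alpha^{-2/3})\to\mathcal M(s^{3/2})$ for all $s>0$. After tilting by $e^{-\omega}$, the rescaled measures have moment generating functions that converge near the origin, so they converge weakly. Undoing the tilt gives vague convergence to a measure with Laplace transform $\mathcal M(s^{3/2})$. Its mass is $\mathcal M(0+)=1$, so the convergence is weak. ∎

*Proof of (c).* At fixed $\alpha$, (5.1) gives $G(T)-1=O(T^{3/2})$. Hence $\mu_\alpha$ has mean zero. Put $h(u)=e^{-u}-1+u$ and $\varepsilon=\alpha E^{-3/2}\to0$. Since $\mathbb EY=\frac43\sqrt{2/\pi}$, (5.1) yields
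$$
\frac1\varepsilon\int h(s\omega/E)\,\mu_\alpha(d\omega)=\frac{G(s/E)-1}\varepsilon\to s^{3/2}\,\mathbb EY=\frac{\sqrt2}\pi\int_0^\infty h(su)\frac{du}{u^{5/2}}.
$$
For $u\le0$ and $0\le c\le1$, we have $h(cu)\le c^2e^{-u}$. Taking $c=s\varepsilon^{2/3}$ shows that negative $\omega$ contribute at most $s^2\varepsilon^{1/3}\mathcal M(1)$ to the left side. They may therefore be discarded.

Let $\pi_\alpha$ be $\varepsilon^{-1}$ times the law of $\omega/E$, restricted to $(0,\infty)$. For $s\ge0$,
$$
h((s+2)u)-2h((s+1)u)+h(su)=e^{-su}(1-e^{-u})^2.
$$
By the continuity theorem for Laplace transforms, $(1-e^{-u})^2\pi_\alpha(du)$ converges weakly to $\frac{\sqrt2}\pi(1-e^{-u})^2u^{-5/2}du$. Consequently, $\pi_\alpha([1,\infty))\to\frac{2\sqrt2}{3\pi}$. This completes the proof of Theorem 1.1. ∎

## 6. Upper bound for the phonon weights

In this section, we establish the first half of the limit in Theorem 1.2.

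**Theorem 6.1.** *If $n/\lambda\to\nu$, then $\limsup\lambda^{-1}\log Z_n\le-I(\nu)$. Moreover, there is a constant $C$ such that $Z_n\le2^{-n}e^{C\lambda}$ for all $n$ and all large $\lambda$.*

We first consider the variational problem that arises. Write $r=e^{-T}$, and set
$$
\Theta_T=\sup_\psi\Big\{-2A_T+\frac r{1-r}\|y_T\|^2+\nu\log(\|z_T\|^2+\nu r)\Big\}.
$$

**Lemma 6.2.** *We have $\limsup_{T\to\infty}\Theta_T\le\nu\log\nu-\nu-I(\nu)$.*

*Proof.* By (2.2) and Cauchy–Schwarz,
$$
\|y_T\|^2\le3g+A_T,\qquad\|z_T-z_S\|^2\le e^{-2S}(3g+A_T)\quad(0\le S\le T).\tag{6.1}
$$
The constant profile $\psi_P$ bounds $\Theta_T$ from below, uniformly in $T\ge1$. Choose profiles within $1/T$ of the supremum. By (6.1), they satisfy $A_T\le C$. If $\nu>0$, they also satisfy $\|z_T\|^2+\nu r\ge c>0$.

There is $S\in[T/2,T]$ such that
$$
g-P(\psi_S)+\|\sigma_S-y_S\|^2\le2C/T.
$$
By compactness of Pekar maximizing sequences, $\|y_S-\phi_w\|\to0$ for suitable $w=w(T)$.

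Let $\tilde\psi$ equal $\psi$ on $[0,S)$ and $\psi_P(\cdot-w)$ afterwards. This profile is admissible. By (2.5) and (6.1),
$$
A_\infty(\tilde\psi)\le A_T(\psi)+o(1),\qquad\|z_\infty(\tilde\psi)-z_T(\psi)\|=o(1).
$$
Thus $\Theta_T\le-2A_\infty(\tilde\psi)+\nu\log\|z_\infty(\tilde\psi)\|^2+o(1)$. This proves Lemma 6.2. ∎

*Proof of Theorem 6.1.* For real $f$ and $0<r<1$, define $R_r(f)\operatorname{Exp}(h)=\operatorname{Exp}(f+\sqrt r\,h)$. The map
$$
\operatorname{Exp}(h)\otimes\operatorname{Exp}(h')\mapsto\operatorname{Exp}(\sqrt r\,h+\sqrt{1-r}\,h')
$$
is the second quantization of a contraction. Taking $h'=f/\sqrt{1-r}$ gives
$$
\|R_r(f)\|\le\exp\frac{\|f\|^2}{2(1-r)}.
$$
Since $u^{N/2}R_r(f)=R_{ur}(\sqrt u\,f)$, it follows that
$$
\|\Pi_nR_r(f)\|^2\le u^{-n}\exp\frac{u\|f\|^2}{1-ur}\qquad(0<u<1/r).\tag{6.2}
$$

The adjoint acts by $R_r(f)^*\operatorname{Exp}(h)=e^{\langle f,h\rangle}\operatorname{Exp}(\sqrt r\,h)$. Let $\Gamma(\theta_x)$ be the unitary second quantization of $\theta_x$. With $r=e^{-T}$, formulas (2.6) and (2.8) give
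$$
\Phi_{T+S}=\mathbb E\big[e^{\lambda Q_T/2}R_r(\alpha z_T)R_r(\alpha y_T)^*\Gamma(\theta_{X_T})\Phi_S\big].
$$
Apply $\Pi_n$, divide by $\|\Phi_S\|$, and let $S\to\infty$. By (2.3) and (2.7),
$$
\sqrt{Z_n}\le e^{-g\lambda T}\,\mathbb E\Big[\exp\Big(\frac\lambda2Q_T+\frac{\lambda\|y_T\|^2}{2(1-r)}\Big)\|\Pi_nR_r(\alpha z_T)\|\Big].\tag{6.3}
$$
Taking $T=1$ and $u=2$ in (6.2), and applying Proposition 3.1, proves the second assertion.

For the first assertion, put $\nu_n=n/\lambda$. Choose $1/u=r+\|z_T\|^2/\nu_n$, or let $u\to0$ if $n=0$. Then
$$
\begin{aligned}
\lambda^{-1}\log\|\Pi_nR_r(\alpha z_T)\|^2
&\le\nu_n-\nu_n\log\nu_n+\nu_n\log(\|z_T\|^2+\nu_nr)\\
&\le\nu-\nu\log\nu+\nu\log(\|z_T\|^2+\nu r)+\varepsilon(1+\|z_T\|^2).
\end{aligned}
$$
The last inequality holds for any fixed $\varepsilon>0$ and all large $\lambda$, uniformly in the path.

We now apply Proposition 3.1 to (6.3), with
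$$
k_1=e^{-|s-t|}+\frac{e^{s+t-2T}}{1-r},\qquad k_2=e^{-s-t}.
$$
The resulting supremum is finite and convex in $\varepsilon\in\mathbb R$, so we may let $\varepsilon\to0$. By (2.4),
$$
\limsup\lambda^{-1}\log Z_n\le\nu-\nu\log\nu+\Theta_T.
$$
Letting $T\to\infty$ and using Lemma 6.2 proves Theorem 6.1. ∎

## 7. Lower bound for the phonon weights

In this section, we establish the matching lower bound.

**Theorem 7.1.** *If $n/\lambda\to\nu$, then $\liminf\lambda^{-1}\log Z_n\ge-I(\nu)$.*

The main step is an estimate for arbitrarily long paths at fixed $\lambda$.

**Lemma 7.2.** *For every $\delta>0$, there are a finite set $\mathcal W\subset\mathbb R^3$ and a constant $c>0$ with the following property. For every sufficiently large $\lambda$, there is $w\in\mathcal W$ such that*
$$
\mathfrak m_S(w):=\mathbb E\big[e^{\lambda(Q_S+\|z_S\|^2)/2};\ \|z_S-\phi_w\|\le\delta\big]\ge c\,\|\Phi_S\|
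$$
*along a sequence $S\to\infty$.*

*Proof.* Fix a small $\varepsilon\in(0,1)$, depending on $\delta$. We choose the remaining parameters in this order: $\tau\le\varepsilon$ small, $\lambda$ large, and $m$ large.

Divide $[0,L]$, where $L=m\tau$, into intervals $\Delta_1,\dots,\Delta_m$ of length $\tau$. Let $s_i$ be the field of the normalized occupation measure of $X$ on $\Delta_i$. Put
$$
b_i=1\Big\{\inf_w\|s_i-\phi_w\|>\varepsilon\Big\},\qquad d_i=\tau\sum_je^{-\tau|i-j|}\|s_i-s_j\|^2.
$$
Let $\mathbf P$ be the probability measure with density $e^{\lambda Q_L/2}/G(L)$.

**Step 1: finding a good interval.** On $\Delta_i\times\Delta_j$, we have $e^{-|s-t|}\le e^\tau e^{-\tau|i-j|}$. Expanding $\|s_i-s_j\|^2$ gives
$$
\frac12Q_L\le c_\tau\tau\sum_i\|s_i\|^2-\frac\tau4\sum_id_i,\qquad c_\tau=e^\tau\frac\tau2\coth\frac\tau2.
$$
Note that $c_\tau\to1$ as $\tau\to0$. Under $\mathbb P$, the pairs $(\|s_i\|,b_i)$ are independent and identically distributed. Also, $G(L)\ge Z_0e^{g\lambda L}$ by (2.3). Hence, for $\gamma>0$,
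$$
\mathbf E\exp\Big(\lambda\tau\sum_i(d_i/4+\gamma b_i)\Big)\le Z_0^{-1}e^{-g\lambda L}\Big(\mathbb E\,e^{\lambda\tau(c_\tau\|s_1\|^2+\gamma b_1)}\Big)^m.\tag{7.1}
$$

The law of $s_1$ depends only on $t=\lambda\tau$. The function
$$
f(a)=\limsup_{t\to\infty}t^{-1}\log\mathbb E\,e^{t(a\|s_1\|^2+\gamma b_1)}
$$
is convex, and is finite by Proposition 3.1. By (2.9), we can fix $\gamma=\gamma(\varepsilon)>0$ such that $f(1)\le g$. Then $f(c_\tau)\le g+o(1)$ as $\tau\to0$.

Apply Jensen's inequality to (7.1). With the parameters chosen in the stated order, we obtain
$$
\frac1m\sum_i\mathbf E(d_i+b_i)\le\frac{\varepsilon^2}8.
$$
By Markov's inequality, some $i\in[m/3,2m/3]$ satisfies
$$
\mathbf P(d_i\le\varepsilon^2,\ b_i=0)\ge\frac12.\tag{7.2}
$$

**Step 2: the fields on the two sides.** For $t\in\Delta_i$, define
$$
\zeta^\pm=\int_{\{s\in[0,L]:\,\pm(s-t)>0\}}e^{-|s-t|}\sigma(\delta_{X_s})\,ds,\qquad\bar\zeta^\pm=\tau\sum_{\pm(j-i)\ge0}e^{-\tau|i-j|}s_j.
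$$
All these functions are nonnegative, and pointwise
$$
|\zeta^\pm-\bar\zeta^\pm|\le(e^\tau-1)\bar\zeta^\pm+\tau s_i.
$$
For large $m$, the coefficients in $\bar\zeta^\pm$ sum to $1+O(\tau)$.

On the event in (7.2), choose $x$ with $\|s_i-\phi_x\|\le2\varepsilon$. Cauchy–Schwarz and $d_i\le\varepsilon^2$ give $\|\bar\zeta^\pm-s_i\|\le C\varepsilon$, with $C$ an absolute constant. Thus, for $\varepsilon$ small enough,
$$
\|\zeta^\pm-\phi_x\|\le\delta/2\qquad\text{for all }t\in\Delta_i.
$$

**Step 3: the position of the electron.** Fix a smooth function $0\le\chi\le1$, supported in $\{|x|\le R\}$, with $\int\chi\psi_P^2\ge3/4$. We have
$$
\Big|\int\chi(\cdot-x)\,d(\rho-\rho')\Big|\le(4\pi)^{-1/2}\|\nabla\chi\|\,\|\sigma(\rho)-\sigma(\rho')\|.
$$
For small $\varepsilon$, it follows that $|X_t-x|\le R$ for at least half of the times $t\in\Delta_i$.

Choose a finite set $\mathcal W$ such that $\{\phi_w:w\in\mathcal W\}$ is $\delta/2$-dense in $\{\phi_w:|w|\le R\}$. By (7.2) and Fubini's theorem, there are deterministic $t\in\Delta_i$ and $w\in\mathcal W$ such that
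$$
\mathbf P\big(\|\theta_{-X_t}\zeta^\pm-\phi_w\|\le\delta\text{ for both signs}\big)\ge\frac1{4|\mathcal W|}.
$$

**Step 4: cutting the path.** Under $\mathbb P$, the paths $X_{t\pm\cdot}-X_t$ are independent Brownian motions. Their cross term in $Q_L$ is $2\langle\zeta^-,\zeta^+\rangle\le\|\zeta^-\|^2+\|\zeta^+\|^2$. Therefore
$$
\mathfrak m_t(w)\,\mathfrak m_{L-t}(w)\ge\frac{G(L)}{4|\mathcal W|}=\frac{\langle\Phi_t,\Phi_{L-t}\rangle}{4|\mathcal W|}\ge\frac{\|\Phi_t\|\,\|\Phi_{L-t}\|}{8|\mathcal W|}.
$$
The last inequality holds for large $m$, by (2.7). One of $S=t$ and $S=L-t$ thus satisfies the required bound, with $c=(8|\mathcal W|)^{-1/2}$. Let $m\to\infty$ along a subsequence on which $w$ is constant. This proves Lemma 7.2. ∎

*Proof of Theorem 7.1.* Let $\psi$ be admissible. After a translation, we may take $T$ so large that $\psi_t=\psi_P$ for $t\ge T$. Set $h=z_\infty(\psi)/\|z_\infty(\psi)\|$, a nonnegative unit vector. By (2.6) and (2.8),
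$$
\langle h^{\otimes n},\Phi_{T+S}\rangle\ge\frac{\alpha^n}{\sqrt{n!}}\,\mathbb E\Big[e^{\lambda(Q_T/2+Q_S'/2+\langle y_T,\theta_{X_T}z_S'\rangle)}\langle h,z_T\rangle^n\Big].
$$

Fix $\delta\in(0,1/2)$, and take $w$ and $S$ from Lemma 7.2. Restrict the expectation to
$$
\|z_S'-\phi_w\|\le\delta,\qquad X_T\in O_w:=\{x:\|\phi_{w+x}-\phi_0\|<\delta\}.
$$
On this event, $\|z_S'\|\le\sqrt{2g}+\delta$, and
$$
\langle y_T,\theta_{X_T}z_S'\rangle\ge\langle y_T,\phi_0\rangle-2\delta\|y_T\|\ge\langle y_T,\phi_0\rangle-\delta(1+Q_T).
$$
Integrate over the primed path using Lemma 7.2, divide by $\|\Phi_S\|$, and let $S\to\infty$. We obtain
$$
\sqrt{Z_n}\ge\frac{c\,\alpha^n}{\sqrt{n!}}\,e^{TE_0-\lambda\delta-\lambda(\sqrt{2g}+\delta)^2/2}\min_{w\in\mathcal W}\mathbb E\Big[e^{\lambda((1/2-\delta)Q_T+\langle y_T,\phi_0\rangle)}\langle h,z_T\rangle^n;\ X_T\in O_w\Big].
$$

The three functionals in this expectation are integrals of nonnegative lower semicontinuous functions. They are therefore weakly lower semicontinuous in $\mathcal L$. Apply Lemma 3.2 to the profile $\psi$, use Stirling's formula and (2.3), and then let $\delta\to0$. With all functionals now evaluated at $\psi$, this gives
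$$
\begin{aligned}
\liminf\lambda^{-1}\log Z_n
&\ge\nu-\nu\log\nu+2\nu\log\langle h,z_T\rangle+Q_T+2\langle y_T,\phi_0\rangle-2g-2K-2gT\\
&=\nu-\nu\log\nu+2\nu\log\langle h,z_T\rangle-2A_\infty.
\end{aligned}
$$
The equality follows from (2.4) and (2.5). As $T\to\infty$, $\langle h,z_T\rangle\to\|z_\infty\|$. Optimizing over $\psi$ proves Theorem 7.1. ∎

Theorems 6.1 and 7.1 give the limit in Theorem 1.2 along every sequence with $n/\lambda\to\nu$. Consequently, $I$ is continuous, and the convergence is uniform for bounded $n/\lambda$. A bounded interval contains only $O(\lambda)$ possible values of $N/\lambda$, and Theorem 6.1 gives exponential tightness. The large deviation principle follows.

## Appendix A. Comparison with the Poisson law

In this appendix, we prove the remaining assertions of Theorem 1.2.

**Lower bounds.** For $u,x>0$, we have $\nu\log\nu-\nu-\nu\log x\ge\nu\log u-ux$. By (2.4),
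$$
u\|z_T\|^2-2A_T=Q[k]-2K-2gT,\qquad k=e^{-|s-t|}+e^{s+t-2T}+ue^{-s-t}.
$$
Here $\int_0^Tk(s,t)\,ds\le2c(t)$, where $c(t)=1+\frac{u-1}2e^{-t}$. Hence $Q[k]\le2\int_0^Tc(t)\|\sigma_t\|^2dt$. By (2.1), the displayed expression is at most $2g\int_0^T(c^2-1)\,dt$. Letting $T\to\infty$ gives
$$
I(\nu)\ge\sup_{u>0}\Big\{\nu\log u-2g(u-1)-\frac g4(u-1)^2\Big\}.
$$
Taking $u$ near $1$ shows that $I\ge0$, with strict inequality for $\nu\ne2g$. The choices $u\to0$ and $u=\sqrt\nu$ give the lower bounds in (1.2).

**Upper bounds.** Let $\psi^a=a^{3/2}\psi_P(a\,\cdot)$, and let $\phi^a$ be its field. Then $g-P(\psi^a)=g(a-1)^2$ and $\|\phi^a\|^2=2ga$. We claim that
$$
\langle\phi^a,\phi^b\rangle\ge2g\min\{a,b\},\qquad\|\phi^a-\phi^b\|^2\le\frac{2g(a-b)^2}{\min\{a,b\}}.\tag{A.1}
$$
The first bound follows from (4.3). For the second, put $q(r)=\sqrt{4\pi}\,r\psi_P(r)$, so that $\int_0^\infty q^2=1$ and $\int_0^\infty q'^2=2g$. Formula (4.3) gives
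$$
\|\partial_a\phi^a\|^2=\frac1a\int_0^\infty q^4.
$$
The one-dimensional inequality $\int q^4\le3^{-1/2}\|q'\|_2\|q\|_2^3$ of [19] bounds the integral by $\sqrt{2g/3}$. A Gaussian trial function gives $g\ge2/(3\pi)>1/6$, so $\sqrt{2g/3}\le2g$. This proves (A.1).

Letting $T\to\infty$ in (2.4) gives, for admissible profiles,
$$
2A_\infty=2\int_0^\infty(g-P(\psi_t))\,dt+\frac12\int_0^\infty\!\!\int_0^\infty e^{-|s-t|}\|\sigma_s-\sigma_t\|^2ds\,dt+\int_0^\infty e^{-t}\|\sigma_t\|^2dt.
$$
Take $\psi_t=\psi^{a(t)}$, with $a(t)=1+\beta e^{-t}$ and $\beta>-1$. We may use this path in (1.4), after approximating $a$ uniformly and in $L^2(dt)$ by step functions that eventually equal $1$. Since
$$
\int_0^\infty\!\!\int_0^\infty e^{-|s-t|}(e^{-s}-e^{-t})^2ds\,dt=\frac13,
$$
estimate (A.1) yields
$$
2A_\infty\le g\Big(2+\beta+\beta^2+\frac{\beta^2}{3\min\{1,1+\beta\}}\Big).\tag{A.2}
$$
The choice $\beta=-1/3$ gives $I(0)\le\frac{11}6g$.

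As $\beta\to0$, (A.1) gives $\|z_\infty\|^2=g(2+\beta)+O(\beta^2)$. Therefore
$$
I(\nu)\le\nu\log\frac\nu{2g}-\nu+2g+\beta\Big(g-\frac\nu2\Big)+O(\beta^2).
$$
Taking $\beta=0$ gives $I(2g)=0$. For $\nu\ne2g$, a small $\beta$ of the appropriate sign gives the strict upper bound in (1.1).

Finally, take $\beta=\sqrt\nu$ with $\nu$ large. Then $A_\infty=O(\nu)$ by (A.2), and $\|z_\infty\|^2\ge c\sqrt\nu$ by (A.1). Hence $I(\nu)\le\frac12\nu\log\nu+O(\nu)$. This completes the proof of Theorem 1.2. ∎
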